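\documentclass[11pt]{amsart}
\usepackage[vmargin=1in,hmargin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{question*}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\I}{\mathcal I}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\ch}{ch}

\title[Higher Birman--Craggs homomorphisms]{Higher Birman--Craggs homomorphisms and torsion of every order in the homology of the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

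\begin{document}

\begin{abstract}
We construct analogues of the Birman--Craggs homomorphisms on the higher homology of the Torelli group. For each prime $p$, their images contain elements of arbitrarily large $p$-power order. Combining them with abelian cycles, we show that every finite abelian group embeds in the integral homology of the Torelli group, in a fixed degree and for all sufficiently large genus.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Torsion in the homology of the Torelli group}
Write $\Mod_g$, $\Mod_{g,1}$ and $\Mod_g^1$ for the mapping class groups of an oriented genus $g$ surface that is closed, has one marked point, or has one boundary component. Each of them surjects onto $\Sp_{2g}(\Z)$, and the kernels are the \emph{Torelli groups} $\I_g$, $\I_{g,1}$ and $\I_g^1$. Gaifullin \cite{Gaifullin} recently proved that their homology is finitely generated in a range of degrees growing with $g$. Together with work of Kupers--Randal-Williams \cite{KRW}, this determines $H^*(\I_g^1;\Q)$ in a stable range.

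The torsion is much less well understood. Birman--Craggs \cite{BC} used the Rochlin invariant to define homomorphisms $\I_g\to\Z/2$, which Johnson \cite{JohnsonBCJ} assembled into the Birman--Craggs--Johnson (BCJ) homomorphism. He proved that it detects all the torsion in $H_1$ \cite{JohnsonIII}. In higher degrees, the BCJ homomorphism has been studied by evaluating it on \emph{abelian cycles}, the homology classes carried by commuting elements. Brendle--Farb \cite{BrendleFarb} did this in degree two, and Holden \cite{Holden} did it for the handlebody Torelli group. Vladimirov \cite{Vladimirov} treated abelian cycles of separating twists in higher degrees. The BCJ homomorphism takes values in an $\F_2$-vector space, so it cannot tell an element of order $2$ from one of order $4$. This leaves the following question.

\begin{question*}
Which finite abelian groups occur as subgroups of $H_d(\I_g;\Z)$ with $g\gg d$? In particular, is the $2$-primary torsion killed by $2$, as it is when $d=1$, or at least by a power of $2$ independent of $d$?
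\end{question*}

\subsection{Main result}
Our answer is that all of them occur.

\begin{maintheorem}\label{thmA}
For every $N\geq 2$ there is an integer $d$ with the following property. Fix $r\geq 0$, and let $G$ be $\I_g$ or $\I_g^1$. For all sufficiently large $g$, the group $H_{d+r}(G;\Z)$ contains a direct sum of copies of $\Z/N$, and the number of copies is bounded below by a positive constant times $g^{3r}$.
\end{maintheorem}

One can take $d$ to be the maximum of $2p(p-1)(m+4)+1$ over the prime powers $p^m>1$ dividing $N$. The case $r=1$ shows that each finite abelian group of exponent $N$ embeds in $H_{d+1}(\I_g;\Z)$ once $g$ is large.

\subsection{Higher Birman--Craggs homomorphisms}
We follow the plan of \cite{BrendleFarb,Holden}: find a torsion invariant of Rochlin type, and then use commuting mapping classes to produce many independent homology classes. The new work lies in the first step.

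The Rochlin invariant comes from a gap between two divisibility statements. The signature of an even unimodular lattice can be $8$, but the signature of a closed smooth spin $4$-manifold is divisible by $16$. We find a similar gap in higher degrees, between families of symplectic lattices and families of surfaces, and this gap grows without bound.

Let $\pi\colon B\I_{g,1}\to B\I_g$ be the universal surface bundle, and let $e$ be the Euler class of its vertical tangent bundle. Fix a prime $p$ and an integer $j\geq 1$, and put
\begin{equation}\label{eq:numbers}
a=p(p-1),\qquad k=ja+1,\qquad n=2k.
\end{equation}
We will show that there is an integral class $w$ with $e^a=p^{p+1}w$ in $H^{2a}(\I_{g,1};\Q)$. Since $k$ is odd, the class $\pi_!(e^2w^j)\in H^n(\I_g;\Z)$ vanishes rationally. It therefore defines a homomorphism on the torsion subgroup one degree lower,
\[
\sigma_{p,j}\colon \Tors H_{n-1}(\I_g;\Z)\longrightarrow \Q/\Z,
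\]
which we call a \emph{higher Birman--Craggs homomorphism}.

\begin{maintheorem}\label{thmB}
Let $p$ be a prime and $j\geq 4$. There is an integer $h$ such that, for every $g\geq h$ and every choice of $w$, the image of the composition
\[
\Tors H_{n-1}(\I_h^1;\Z)\longrightarrow \Tors H_{n-1}(\I_g;\Z)\xrightarrow{\ \sigma_{p,j}\ }\Q/\Z
\]
contains an element of order $p^{j-4}$. If $p$ is odd, it contains one of order $p^{j-1}$.
\end{maintheorem}

We do not claim that these degrees are optimal, and we do not compute the full torsion subgroups. For surfaces with boundary, a much shorter argument already finds torsion of order greater than $2$ in degree three.

\begin{maintheorem}\label{thmC}
For $g\gg0$, the group $H_3(\I_g^1;\Z)$ contains an element of order $12$.
\end{maintheorem}

\subsection{Structure of the paper and related work}
Section \ref{sec:background} lists the results that we quote. Section \ref{sec:euler} proves the divisibility statement for surfaces and deduces Theorem \ref{thmC}. For the full mapping class group, the divisibility of characteristic classes was studied by Galatius--Madsen--Tillmann \cite{GMT}.

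Sections \ref{sec:spheres} and \ref{sec:towers} treat lattices. The classes in Section \ref{sec:spheres} are built from cyclotomic lattices and Bott elements, an idea taken from Feng--Galatius--Venkatesh \cite{FGV}. Section \ref{sec:towers} proves a symplectic version of results of Calegari--Emerton \cite{CE} and Calegari \cite{Calegari} on congruence subgroups of $\operatorname{SL}_n(\Z)$. The way it uses unipotent subgroups goes back to Suslin's work on excision in $K$-theory. We compare the two sides in Section \ref{sec:image} to prove Theorem \ref{thmB}. In Section \ref{sec:abelian} we derive Theorem \ref{thmA} using abelian cycles.

\section{Torelli groups and symplectic groups}\label{sec:background}

Throughout, the genus is at least $3$ and $v_p$ denotes the $p$-adic valuation.

\subsection{Symplectic groups}
Let $a_1,b_1,\dots,a_h,b_h$ be a symplectic basis of $\Z^{2h}$. For $x\in\Z^{2h}$, let $t_x$ be the map $y\mapsto y+\langle y,x\rangle x$. We call $t_x$ a \emph{transvection} when $x$ is primitive. All transvections are conjugate. For a ring $R$, let $X_h(R)$ be the semisimplicial set whose $s$-simplices are the sequences $(v_0,\dots,v_s)$ forming a basis of an isotropic direct summand of $R^{2h}$.

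\begin{theorem}[Mennicke \cite{Mennicke}]\label{thm:mennicke}
The kernel of $\Sp_{2h}(\Z)\to\Sp_{2h}(\Z/\ell)$ is generated by the $\ell$-th powers of transvections.
\end{theorem}

\begin{theorem}[Mirzaii--van der Kallen \cite{MvdK}]\label{thm:stability}
Fix $d$. The following hold for all sufficiently large $h$, simultaneously for $R=\Z$ and for all $R=\Z/p^m$. The space $X_h(R)$ is $d$-connected, and $\Sp_{2h}(R)\to\Sp_\infty(R)$ induces an isomorphism on integral homology in degrees at most $d$.
\end{theorem}

\subsection{Stable homology of the Torelli group}

\begin{theorem}\label{thm:torelli}
Fix $d$. The following hold for all sufficiently large $h$.
\begin{enumerate}
\item The group $H_d(\I_h^1;\Z)$ is finitely generated, and transvections act on it unipotently.
\item The space $H^d(\I_h^1;\Q)$ is spanned by products of classes of degree one.
\end{enumerate}
\end{theorem}

Gaifullin \cite{Gaifullin} proves the two properties in (1) for $H_d(\I_h;\Z)$ when $d\leq h-2$. They pass to $\I_h^1$ through the Serre spectral sequences of the surface bundle $B\I_{h,1}\to B\I_h$ and the circle bundle $B\I_h^1\to B\I_{h,1}$. Part (2) follows from the computation of Kupers--Randal-Williams \cite{KRW}, which is unconditional by the finiteness and algebraicity theorems of \cite{Gaifullin}. According to that computation, twisted Miller--Morita--Mumford classes generate the stable cohomology, and these are polynomials in classes of degree one \cite{KM,KRW}.

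\subsection{Characteristic classes}
The maps $B\Sp_{2g}(\Z)\to B\Sp_{2g}(\R)\simeq BU(g)$ define the Hodge bundle, up to duality. Let $s_k\in H^{2k}(B\Sp_{2g}(\Z);\Z)$ be its $k$-th Newton class, so that $s_k=k!\,\ch_k$ rationally. This class is additive under direct sums. For a bundle $\pi$ of closed surfaces, put $\kappa_k=\pi_!(e^{k+1})$. When $k$ is odd, Mumford's formula \cite{Mumford} says that
\begin{equation}\label{eq:mumford}
s_k=\pm\frac{B_{k+1}}{k+1}\,\kappa_k\quad\text{in } H^{2k}(\Mod_g;\Q),
\end{equation}
where $B_{k+1}\neq0$ is the Bernoulli number. Hence $\kappa_k$ vanishes rationally on $\I_g$ for odd $k$.

\section{Divisibility of the Euler class}\label{sec:euler}

\subsection{An integrality lemma}
Here $K^*$ denotes complex topological $K$-theory.

\begin{lemma}\label{lem:integral}
Let $B$ be a finite connected complex with a map to $B\I_{g,1}$. There is a class $\xi\in K^0(B)$ with
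\[
\ch\xi=\sum_{i\geq0}\frac{e^i}{(i+1)!}.
\]
\end{lemma}

\begin{proof}
The map classifies a surface bundle $\pi\colon E\to B$ with a section whose normal bundle has Euler class $e$. The monodromy on the cohomology of the fiber is trivial and there is a section, so every degree one class on the fiber extends to $E$. Choose $x_1,\dots,x_{2g}\in H^1(E;\Z)$ restricting to a basis, with $\pi_!(x_1x_2)=1$. Representing $x_i$ by a map to the circle gives $\hat x_i\in K^1(E)$ with $\ch\hat x_i=x_i$. By the Leray--Hirsch theorem, the elements
\[
1,\quad \hat x_1,\ \dots,\ \hat x_{2g},\quad \hat x_1\hat x_2
\]
form a basis of $K^*(E)$ over $K^*(B)$.

Let $u\in H^2(E;\Z)$ be the class dual to the section, and let $\mathcal L$ be the line bundle with $c_1(\mathcal L)=u$. Define $\xi$ to be the coefficient of $\hat x_1\hat x_2$ in $\mathcal L$. We have $\pi_!(1)=\pi_!(x_i)=0$ for degree reasons, so the projection formula gives $\pi_!(\ch\mathcal L)=\ch\xi$. On the other hand, $\ch\mathcal L=\exp(u)$ and $\pi_!(u^{i+1})=e^i$.
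\end{proof}

\begin{proposition}\label{prop:divisible}
On integral homology classes of $\I_{g,1}$, the class $e^2$ takes values in $24\Z$. For each prime $p$, the class $e^{p(p-1)}$ takes values in $p^{p+1}\Z$.
\end{proposition}

\begin{proof}
Any homology class is carried by a finite connected complex, so we may use Lemma \ref{lem:integral}. The $i$-th Newton class of $\xi$ is rationally $e^i/(i+1)$. Its total Chern class is therefore rationally equal to
\[
\exp\Big(\sum_{i\geq1}\frac{(-1)^{i-1}e^i}{i(i+1)}\Big)=\sum_{l\geq0}\gamma_l\,e^l,\qquad \gamma_l\in\Q.
\]
Thus each $\gamma_le^l$ takes integer values. Since $\gamma_2=\frac18-\frac16=-\frac1{24}$, the first claim follows.

For the second claim we show that $v_p(\gamma_a)=-(p+1)$, where $a=p(p-1)$. We have
\[
\gamma_a=\sum_{\sum i m_i=a}\ \prod_i\frac{\pm1}{m_i!\,\big(i(i+1)\big)^{m_i}}.
\]
The term with $m_{p-1}=p$ has valuation $-(p+1)$. In any other term, the denominator of the $i$-th factor has valuation at most $im_i/(p-1)$. If $p\nmid i(i+1)$, this holds because $v_p(m_i!)\leq m_i/(p-1)$. If $p\mid i(i+1)$, then $i\geq p-1$ and $m_i<p$. Also $v_p(i(i+1))=1$, since $i+1<p^2$. The valuation is then $m_i$, which satisfies the bound. So every other term has valuation at least $-a/(p-1)=-p$.
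\end{proof}

\subsection{The homomorphisms $\sigma_{p,j}$}\label{sec:definition}
Use the notation \eqref{eq:numbers}. By Proposition \ref{prop:divisible} and the universal coefficient theorem, there is $w\in H^{2a}(\I_{g,1};\Z)$ with $e^a=p^{p+1}w$ rationally. Put
\[
W=\pi_!(e^2w^j)\in H^n(\I_g;\Z).
\]
Rationally we have $p^{j(p+1)}W=\kappa_k=0$. Hence $W$ lies in the subgroup $\Ext(H_{n-1}(\I_g;\Z),\Z)$. We define $\sigma_{p,j}$ to be its image in
\[
\Ext(\Tors H_{n-1}(\I_g;\Z),\Z)=\Hom(\Tors H_{n-1}(\I_g;\Z),\Q/\Z).
\]
This construction is natural in the group. When $H_{n-1}(\I_h^1;\Z)$ is finitely generated, the image in Theorem \ref{thmB} is therefore cyclic, and its order is the order of the pullback of $W$ to $H^n(\I_h^1;\Z)$.

\subsection{Proof of Theorem \ref{thmC}}
The kernel of $\I_g^1\to\I_{g,1}$ is generated by the boundary twist. The Gysin sequence of this central extension contains the segments
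\begin{gather*}
H_2(\I_{g,1})\xrightarrow{\ e\ }\Z\longrightarrow H_1(\I_g^1),\\
H_4(\I_{g,1})\xrightarrow{\ e\cap\ }H_2(\I_{g,1})\longrightarrow H_3(\I_g^1)\longrightarrow H_3(\I_{g,1}),
\end{gather*}
with integer coefficients. By Johnson's computation of $H_1(\I_g^1)$ in terms of the BCJ homomorphism \cite{JohnsonIII}, the boundary twist has order $2$ there. So there is $z\in H_2(\I_{g,1})$ with $\langle e,z\rangle=2$. Let $\hat z\in H_3(\I_g^1)$ be its image.

If $l\hat z=0$, then $lz=e\cap y$ for some $y$. Proposition \ref{prop:divisible} gives $2l=\langle e^2,y\rangle\in24\Z$, so $12\mid l$. It remains to see that $\hat z$ has finite order. All of $H^1(\I_g^1;\Q)$ is pulled back from $\I_{g,1}$. By Theorem \ref{thm:torelli}(2), so is all of $H^3(\I_g^1;\Q)$ when $g$ is large. These classes vanish on $\hat z$, because $\hat z$ maps to zero in $H_3(\I_{g,1})$. \qed

\section{Spheres in symplectic $K$-theory}\label{sec:spheres}

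Fix a prime $p$. Using a functorial model for the plus construction, put
\[
Y=B\Sp_\infty(\Z)^+,\qquad Y_m=B\Sp_\infty(\Z/p^m)^+,\qquad F_m=\operatorname{hofib}(Y\to Y_m).
\]
The spaces $Y$ and $Y_m$ are simply connected. They are infinite loop spaces under direct sum, and $Y\to Y_m$ is an infinite loop map. Their homology groups are finitely generated by Theorem \ref{thm:stability}, so the homotopy groups of all three spaces are finitely generated. The class $s_k$ is defined on $Y$, where it is primitive. We use the same name for its pullback to $F_m$.

\begin{lemma}\label{lem:simply}
The space $F_m$ is simply connected.
\end{lemma}

\begin{proof}
It is connected, and $\pi_1F_m$ is the cokernel of $H_2(Y;\Z)\to H_2(Y_m;\Z)$. By the five-term sequence, this is the group of $\Sp_\infty(\Z)$-coinvariants of the abelianization of the level $p^m$ subgroup. By Theorem \ref{thm:mennicke}, it is generated by the common class $c$ of the $p^m$-th powers of transvections. Raising the identity
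\[
t_{a_1}t_{a_2}t_{a_3}t_{a_1+a_2+a_3}=t_{a_1+a_2}t_{a_1+a_3}t_{a_2+a_3}
\]
among commuting transvections to the power $p^m$ gives $4c=3c$.
\end{proof}

\subsection{Cyclotomic lattices}

\begin{lemma}\label{lem:cyclotomic}
Let $C\subset\C^\times$ be a finite $p$-group with $|C|>2$, and let $x\in H^2(BC;\Z)$ be the first Chern class of the inclusion. There is $\phi\in[BC,Y]$ that maps to zero in every $[BC,Y_m]$ and satisfies $\phi^*s_k=\pm4x^k$ for all odd $k$.
\end{lemma}

\begin{proof}
Let $L=\Q(C)\subset\C$, and let $L^+$ be its maximal real subfield. Choose a nonzero $\delta\in L$ with $\bar\delta=-\delta$. Choose $\theta\in L^+$ that is negative under the given real embedding and positive under all the others. For $\lambda\in\{1,\theta\}$, define a $C$-invariant symplectic form on the $\Q$-vector space $L^4$ by
\[
\omega_\lambda(y,z)=\operatorname{Tr}_{L/\Q}\big(\delta(\lambda y_1\bar z_1+\lambda y_2\bar z_2-y_3\bar z_3-y_4\bar z_4)\big).
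\]
The Hermitian forms $\langle1,1\rangle$ and $\langle\theta,\theta\rangle$ have the same rank and discriminant, so they are isometric at every finite place of $L^+$ \cite{Jacobowitz}. Hence $\omega_1$ and $\omega_\theta$ are $C$-equivariantly isometric over $\Q_\ell$ for every prime $\ell$.

The space $(L^4,\omega_1)$ is a sum of two $C$-invariant Lagrangians. An invariant lattice in one, added to its dual in the other, is an invariant unimodular lattice $\Lambda_1$. Any invariant lattice in $(L^4,\omega_\theta)$ is unimodular at all but finitely many primes. At these primes and at $p$, replace its completion by the image of $\Lambda_1\otimes\Z_\ell$ under a local isometry. This yields an invariant unimodular lattice $\Lambda_\theta$ that is equivariantly isometric to $\Lambda_1$ over $\Z_p$.

The two lattices give homomorphisms from $C$ to an integral symplectic group that are conjugate modulo every $p^m$. Let $\phi$ be the difference of the resulting classes in $[BC,Y]$. It maps to zero in $[BC,Y_m]$.

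Over $\R$, each form splits as an orthogonal sum of invariant planes, indexed by a coordinate and a real place of $L^+$. The two forms orient these planes in the same way, except for two planes at the given place. The associated complex representations therefore differ by $\pm2(\chi-\bar\chi)$, where $\chi$ is the inclusion of $C$. For odd $k$ this gives $\phi^*s_k=\pm4x^k$.
\end{proof}

\subsection{Bott elements}

\begin{proposition}\label{prop:spheres}
For every $m$ and every odd $k\geq3$, there is $\alpha\in\pi_{2k}F_m$ with $v_p\langle s_k,\alpha\rangle=v_p(4\cdot k!)$.
\end{proposition}

\begin{proof}
Let $q$ be a large power of $p$, and let $P(q)=S^{2k-1}\cup_qD^{2k}$ be the Moore space. Let $C_\infty\subset\C^\times$ be the group of all roots of unity of $p$-power order. The reduced integral homology of $BC_\infty$ is $\Z/p^\infty$ in odd degrees and zero in even degrees. By the K\"unneth and Hurewicz theorems, $(BC_\infty)^{\wedge k}$ is $(2k-2)$-connected, with $\pi_{2k-1}=\Z/p^\infty$.

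An element of order $q$ in this group extends to a map $P(q)\to(BC_\infty)^{\wedge k}$. This map is injective on $H_{2k-1}(-;\Z)$, hence surjective on $H^{2k}(-;\Z/q)$. Since $BC_\infty\to\C P^\infty$ is a mod $p$ homology equivalence, $H^{2k}((BC_\infty)^{\wedge k};\Z/q)$ is generated by the product $x_1\cdots x_k$ of the Chern classes of the factors. By compactness, we get a finite group $C\subset C_\infty$ with $|C|>2$ and a map
\[
\beta\colon P(q)\longrightarrow(BC)^{\wedge k}
\]
such that $\beta^*(x_1\cdots x_k)$ generates $H^{2k}(P(q);\Z/q)$.

For $S\subset\{1,\dots,k\}$, let $\mu_S\colon(BC)^k\to BC$ multiply the coordinates in $S$. With $\phi$ as in Lemma \ref{lem:cyclotomic}, put
\[
\psi=\sum_S(-1)^{k-|S|}\,\phi\circ\mu_S\in[(BC)^k,Y].
\]
This class vanishes when any one coordinate is set equal to the basepoint. By the stable splitting of a product, it lies in the natural direct summand $[(BC)^{\wedge k},Y]$. It maps to zero in $[(BC)^{\wedge k},Y_m]$. Since $s_k$ is primitive,
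\[
\psi^*s_k=\pm4\sum_S(-1)^{k-|S|}\Big(\sum_{i\in S}x_i\Big)^k=\pm4\cdot k!\,x_1\cdots x_k.
\]
So $\psi\circ\beta$ lifts to a map $P(q)\to F_m$ that pulls $s_k$ back to $4\cdot k!$ times a generator.

Let $q_0$ be the exponent of the $p$-primary torsion of $\pi_{2k-1}F_m$, which does not depend on $q$. Precompose with the map $P(q/q_0)\to P(q)$ that has degree $q_0$ on the bottom cell and degree one on the top cell. The result is null on the bottom cell, so it factors through some $\alpha\colon S^{2k}\to F_m$. Modulo $q/q_0$, the integer $\langle s_k,\alpha\rangle$ is a unit times $4\cdot k!$. For $q$ large, this determines its valuation.
\end{proof}

\section{Towers of congruence subgroups}\label{sec:towers}

Put $\Gamma=\Sp_{2h}(\Z)$ and $G_m=\Sp_{2h}(\Z/p^m)$, and let $\Gamma_m$ be the kernel of the surjection $\Gamma\to G_m$. Viewing $B\Gamma_m$ as the homotopy fiber of $B\Gamma\to BG_m$, we get compatible maps $B\Gamma_m\to F_m$. On homology these are $\Gamma$-equivariant for the trivial action on the target. In this section, homology has coefficients in $\F_p$.

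A tower of abelian groups $(A_m)$ is \emph{pro-zero} if for each $m$ there is $m'\geq m$ such that $A_{m'}\to A_m$ vanishes. Such towers are closed under subobjects, quotients and extensions. A map of towers is a \emph{pro-isomorphism} if its kernel and cokernel are pro-zero.

\subsection{Stabilizers}
The stabilizer in $\Gamma$ of an $s$-simplex of $X_h(\Z)$ has the form $J=U\rtimes\Sp(V)$. Here $V$ is a unimodular sublattice of rank $2(h-s-1)$ and $U$ is unipotent. Write $J_m$ and $\Sp(V)_m$ for the intersections with $\Gamma_m$.

\begin{lemma}\label{lem:stabilizer}
The projection $J_m\to\Sp(V)_m$ and the inclusion $\Sp(V)_m\to J_m$ induce pro-isomorphisms on homology.
\end{lemma}

\begin{proof}
The group $U$ is a central extension of $V^{s+1}$ by the group $Z$ of symmetric integer matrices of size $s+1$. Its intersection with $\Gamma_m$ is an extension of $p^mV^{s+1}$ by $p^mZ$. So the projection is a composition of two surjections, each with kernel $p^mA$ for a free abelian group $A$. The inclusion $p^{m+1}A\to p^mA$ is zero on homology in positive degrees. Hence all rows but the bottom one of the two Hochschild--Serre spectral sequences are pro-zero. This proves the claim for the projection, and the inclusion is a section of it.
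\end{proof}

\begin{lemma}\label{lem:invariant}
Let $V=\langle a_h,b_h\rangle^\perp$. Given $d$ and $m$, there is $m'\geq m$ such that $\Gamma$ fixes the image of $H_d(\Sp(V)_{m'})\to H_d(\Gamma_m)$ pointwise.
\end{lemma}

\begin{proof}
Let $J=U\rtimes\Sp(V)$ be the stabilizer of $a_h$. Conjugation by $f\in U$ preserves $J_{m'}$ and does not change the projection to $\Sp(V)_{m'}$. So for $z\in H_d(J_{m'})$, the class $f_*z-z$ is in the kernel of the projection. By Lemma \ref{lem:stabilizer}, this kernel dies in $H_d(J_m)$ when $m'$ is large. Thus $U$ fixes the image in question. So does the corresponding group $U'$ for $b_h$.

It remains to check that $U$ and $U'$ generate $\Gamma$. The group $U$ contains $t_{a_h}$ and $t_{a_h+v}t_{a_h}^{-1}t_v^{-1}$ for all $v\in V$, and $U'$ contains the analogous elements for $b_h$. Conjugating $t_{a_h}$ by elements of $U'$ gives every $t_{a_h+v}$, and then we also get every $t_v$. These elements and $t_{b_h}$ include the standard generators of $\Gamma$.
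\end{proof}

\subsection{Comparison with $F_m$}

\begin{proposition}\label{prop:comparison}
Fix $d$. For all sufficiently large $h$, the towers $R_i=\big(H_i(F_m,B\Gamma_m)\big)_m$ are pro-zero for $i\leq d$.
\end{proposition}

\begin{proof}
The case $d=0$ holds because both spaces are connected. Assume the statement for $d$. Then $H_i(\Gamma_m)\to H_i(F_m)$ is a pro-isomorphism for $i<d$, in every large genus. We show that $R_{d+1}$ is pro-zero for large $h$. Let $I$ be the augmentation ideal of $\F_p[\Gamma]$.

\smallskip
\emph{Step 1: the tower $I\cdot H_d(\Gamma_m)$ is pro-zero.}
The groups $\Gamma$ and $G_m$ act transitively on the $s$-simplices of $X_h(\Z)$ and $X_h(\Z/p^m)$, and reduction is surjective on stabilizers. Hence $X_h(\Z)/\Gamma_m=X_h(\Z/p^m)$. By Theorem \ref{thm:stability}, there is a spectral sequence
\[
E^1_{s,i}=\bigoplus_{\Delta\in X_h(\Z/p^m)_s}H_i\big(\operatorname{Stab}_{\Gamma_m}(\tilde\Delta)\big)
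\]
that converges to $H_{s+i}(\Gamma_m)$ in total degree at most $d$, where $\tilde\Delta$ is a lift of $\Delta$. Including the stabilizers in $\Gamma_m$ and mapping to $F_m$ gives a map of chain complexes
\[
E^1_{*,i}\longrightarrow C_*(X_h(\Z/p^m))\otimes H_i(F_m).
\]
For $i<d$ and $s\leq d+1$, this is a pro-isomorphism. For a single simplex of $X_h(\Z)$, this follows from Lemma \ref{lem:stabilizer} and the inductive hypothesis in genus $h-s-1$. The required index $m'$ is the same for all simplices, since they are conjugate under $\Gamma$.

As $X_h(\Z/p^m)$ is $d$-connected, the tower $E^2_{s,i}$ is pro-zero for $i<d$ and $1\leq s\leq d$. Hence the cokernel of $E^1_{0,d}\to H_d(\Gamma_m)$ is pro-zero. By Lemma \ref{lem:stabilizer}, so is the quotient of $H_d(\Gamma_m)$ by the span of the $\Gamma$-translates of the image of $H_d(\Sp(V)_m)$, where $V=\langle a_h,b_h\rangle^\perp$. Step 1 now follows from Lemma \ref{lem:invariant}.

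\smallskip
\emph{Step 2: the tower $R_{d+1}/IR_{d+1}$ is pro-zero.}
Let $Z_m$ be the homotopy pullback of $BG_m\to Y_m\leftarrow Y$. By Theorem \ref{thm:stability}, the maps $BG_m\to Y_m$ and $B\Gamma\to Y$ are homology isomorphisms in a range that grows with $h$ and is independent of $m$. Since $Y_m$ is simply connected, the same is true of $Z_m\to Y$. So $H_{d+1}(Z_m,B\Gamma)=0$ for large $h$.

The map $B\Gamma\to Z_m$ lies over $BG_m$, and on fibers it is $B\Gamma_m\to F_m$. This gives a spectral sequence
\[
E^2_{s,i}=H_s\big(G_m;H_i(F_m,B\Gamma_m)\big)\Longrightarrow H_{s+i}(Z_m,B\Gamma).
\]
Its rows with $i\leq d$ are pro-zero, and $E^\infty_{0,d+1}=0$. Therefore $E^2_{0,d+1}=R_{d+1}/IR_{d+1}$ is pro-zero.

\smallskip
\emph{Step 3: conclusion.}
Consider the exact sequence $H_{d+1}(F_m)\to R_{d+1}\to H_d(\Gamma_m)$. The action on the first term is trivial, so Step 1 shows that $I^2R_{d+1}$ is pro-zero. Applying Step 2 twice shows that $R_{d+1}/I^2R_{d+1}$ is pro-zero. Hence so is $R_{d+1}$.
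\end{proof}

\subsection{A highly connected tower}
Fix $n\geq3$, and take $h$ large enough that Proposition \ref{prop:comparison} holds for $d=n+1$. Let $F_m\langle n\rangle$ be the $(n-1)$-connected cover of $F_m$, formed functorially. Define $M_m$ to be the homotopy pullback of
\[
B\Gamma_m\longrightarrow F_m\longleftarrow F_m\langle n\rangle.
\]
For a tower of spaces we write $H^*(M_\bullet;A)=\varinjlim_mH^*(M_m;A)$.

\begin{lemma}\label{lem:tower}
The spaces $M_m$ are connected. For every finite abelian $p$-group $A$, we have $H^i(M_\bullet;A)=0$ when $0<i<n$, and
\[
H^n(M_\bullet;A)=\varinjlim_m\Hom(\pi_nF_m,A).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:simply}, the fibration $F_m\langle n\rangle\to F_m$ has connected fiber $\Phi_m$ and trivial monodromy. So $M_m$ is connected, and there is a spectral sequence
\[
H_s(F_m,B\Gamma_m)\otimes H_i(\Phi_m)\Longrightarrow H_{s+i}(F_m\langle n\rangle,M_m).
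\]
By Proposition \ref{prop:comparison}, the abutment is pro-zero in degrees at most $n+1$. The direct limit of the relative cohomology therefore vanishes in these degrees, first for $A=\F_p$ and then for all $A$ by induction on $|A|$. Hence $H^i(M_\bullet;A)=H^i(F_\bullet\langle n\rangle;A)$ for $i\leq n$, and the Hurewicz theorem finishes the proof.
\end{proof}

\begin{lemma}\label{lem:serre}
Consider a fibration over $B\Gamma$ with connected fiber $X$. Suppose that for $i\leq n$ the group $H_i(X;\Z)$ is finitely generated and transvections act on it unipotently. Let $E_m$ be the pullback of the fibration to $M_m$, and take coefficients in $\Z/q$ for a power $q$ of $p$. Then $H^i(E_\bullet)\to H^i(X)$ is an isomorphism for $i\leq n-2$, and there is an exact sequence
\[
H^{n-1}(E_\bullet)\longrightarrow H^{n-1}(X)\xrightarrow{\ \partial\ }H^n(M_\bullet)\longrightarrow H^n(E_\bullet)\longrightarrow H^n(X).
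\]
\end{lemma}

\begin{proof}
For $i\leq n$, a transvection acts unipotently on the finite $p$-group $H^i(X;\Z/q)$, so it acts with $p$-power order. By Theorem \ref{thm:mennicke}, the group $\Gamma_m$ acts trivially for large $m$. Take the direct limit of the Serre spectral sequences of $E_m\to M_m$. For $i\leq n$, Lemma \ref{lem:tower} gives $E_2^{0,i}=H^i(X)$ and $E_2^{s,i}=0$ when $0<s<n$. Both claims follow, with $\partial$ the transgression.
\end{proof}

\section{The image of the higher Birman--Craggs homomorphisms}\label{sec:image}

We now prove Theorem \ref{thmB}. The relation $e^a=p^{p+1}w$ has degree less than $n-1$, so it extends over the tower $M_\bullet$. There it makes $s_k$ more divisible than Proposition \ref{prop:spheres} allows on the base, and the discrepancy must appear as torsion in the fiber.

\subsection{Setup}
Use the notation \eqref{eq:numbers}, and put $b=p+1$. Choose $h$ large enough for Lemma \ref{lem:tower} and for Theorem \ref{thm:torelli} in degrees at most $n$. Fix $g\geq h$ and a class $w$ as in Section \ref{sec:definition}.

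Pull the universal genus $g$ surface bundle back along $\Mod_h^1\to\Mod_g$ to get $\pi\colon\mathcal E\to B\Mod_h^1$. Both $B\Mod_h^1$ and $\mathcal E$ fiber over $B\Gamma$. The fibers are $X=B\I_h^1$ and the total space $X'$ of the surface bundle over $X$. The classes $W$ and $w$ pull back to $X$ and $X'$ respectively.

The fiber $X$ satisfies the hypotheses of Lemma \ref{lem:serre} by Theorem \ref{thm:torelli}(1). So does $X'$, by the Serre spectral sequence of $X'\to X$. Let $E_m$ and $E'_m$ be the two pullbacks to $M_m$. Then $\pi\colon E'_m\to E_m$ is a tower of surface bundles.

Write $B_{k+1}/(k+1)=A/D$ in lowest terms. There is an integer $T\geq1$ with the following three properties.
\begin{enumerate}
\item[(i)] We have $T(e^a-p^bw)=0$ in $H^{2a}(X';\Z)$.
\item[(ii)] We have $TDs_k=\pm TA\kappa_k$ in $H^n(\Mod_h^1;\Z)$.
\item[(iii)] For every power $q$ of $p$, each element of $T\cdot H^{n-1}(X;\Z/q)$ is a sum of products of classes of degree one.
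\end{enumerate}
The relations in (i) and (ii) hold rationally, and the groups in question are finitely generated. For (iii), products of integral classes of degree one span a subgroup of finite index in $H^{n-1}(X;\Z)$, by Theorem \ref{thm:torelli}. Moreover, the cokernel of $H^{n-1}(X;\Z)\to H^{n-1}(X;\Z/q)$ embeds in the finite group $\Tors H^n(X;\Z)$. In particular, $T$ is independent of $q$.

\subsection{Proof of Theorem \ref{thmB}}
Let $p^\mu$ be the $p$-part of the order of $W\in H^n(X;\Z)$. By Section \ref{sec:definition}, we must bound $\mu$ from below. Work with coefficients in $\Z/q$, where $q=p^{jb+2v_p(T)}$.

Since $2a\leq n-2$, Lemma \ref{lem:serre} shows that restriction $H^{2a}(E'_\bullet)\to H^{2a}(X')$ is an isomorphism. So $w$ extends to a class $\tilde w\in H^{2a}(E'_\bullet)$, and (i) gives $Te^a=Tp^b\tilde w$. Applying this relation $j$ times gives $Te^{ja}=Tp^{jb}\tilde w^j$. Multiply by $e^2$ and integrate over the fiber. With $\widetilde W=\pi_!(e^2\tilde w^j)$, we obtain
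\begin{equation}\label{eq:kappa}
T\kappa_k=Tp^{jb}\,\widetilde W\quad\text{in }H^n(E_\bullet).
\end{equation}

The class $\widetilde W$ restricts on $X$ to the reduction of $W$, which is killed by $p^\mu$. By Lemma \ref{lem:serre}, the class $p^\mu\widetilde W$ is the pullback of some $y\in H^n(M_\bullet)$. By (ii) and \eqref{eq:kappa}, the class
\[
T\big(p^\mu Ds_k\mp p^{jb}Ay\big)\in H^n(M_\bullet)
\]
pulls back to zero on $E_\bullet$, so it lies in the image of $\partial$. Classes of degree one on $X$ extend to $E_\bullet$, so $\partial$ vanishes on their products. By (iii), the image of $\partial$ is killed by $T$. Since $T^2p^{jb}$ is divisible by $q$, we conclude that
\[
T^2p^\mu Ds_k=0\quad\text{in }H^n(M_\bullet)=\varinjlim_m\Hom(\pi_nF_m,\Z/q).
\]

This equation holds at some finite level $m$. Evaluating it on the class $\alpha$ of Proposition \ref{prop:spheres} gives
\[
\mu+v_p(D)+v_p(4\cdot k!)\geq j(p+1).
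\]
The von Staudt--Clausen theorem gives $v_p(D)\leq1+v_p(k+1)$, and Legendre's formula gives $v_p((k+1)!)\leq\lfloor k/(p-1)\rfloor$. Therefore
\[
\mu\geq j(p+1)-1-v_p(4)-\Big\lfloor\frac{jp(p-1)+1}{p-1}\Big\rfloor.
\]
The right side is $j-4$ when $p=2$ and $j-1$ when $p$ is odd. \qed

\section{Abelian cycles}\label{sec:abelian}

As in \cite{BrendleFarb,Holden}, we now use mapping classes with disjoint supports, moved around by permutations of the handles, to turn one homology class into many.

\subsection{Products with abelian cycles}
Let $G$ be $\I_g$ or $\I_g^1$, and let $H=\Z^{2g}$ be the first homology of the surface. The Johnson homomorphism $\tau\colon\I_g^1\to\bigwedge^3H$ is surjective and is natural under inclusions of subsurfaces with one boundary component \cite{JohnsonTau}. On $\I_g$ it is defined modulo $(\sum a_i\wedge b_i)\wedge H$.

For a triple $I=\{i_1<i_2<i_3\}$ in $\{h+1,\dots,g\}$, let $\tau_I\in H^1(G;\Z)$ be the coefficient of $a_{i_1}\wedge a_{i_2}\wedge a_{i_3}$ in $\tau$. It is well defined for both choices of $G$, and it vanishes on $\I_h^1$. Let $\mathfrak S_r$ be the collection of all sets of $r$ pairwise disjoint triples of this kind.

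\begin{proposition}\label{prop:abelian}
Let $z\in\Tors H_d(\I_h^1;\Z)$, and suppose that the order of its image $\bar z\in H_d(G;\Z)$ is divisible by $N$. Then $H_{d+r}(G;\Z)$ contains $(\Z/N)^{\mathfrak S_r}$.
\end{proposition}

\begin{proof}
Let $S\in\mathfrak S_r$. By permuting the last $g-h$ handles, we find disjoint genus three subsurfaces $\Sigma_I$, for $I\in S$, that avoid the genus $h$ subsurface. Each has one boundary component, and its homology is spanned by the $a_i,b_i$ with $i\in I$. Choose $f_I$ in the Torelli group of $\Sigma_I$ with $\tau(f_I)=a_{i_1}\wedge a_{i_2}\wedge a_{i_3}$.

The $f_I$ commute with each other and with $\I_h^1$, so they define a homomorphism $\I_h^1\times\Z^r\to G$. Let $z_S\in H_{d+r}(G;\Z)$ be the image of the product of $z$ with the fundamental class of $\Z^r$. It has finite order because $z$ does.

The pullback of $\tau_I$ to $\I_h^1\times\Z^r$ is a coordinate function on $\Z^r$ if $I\in S$, and it is zero otherwise. So for $S'\in\mathfrak S_r$,
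\[
\Big(\prod_{I\in S'}\tau_I\Big)\cap z_S=
\begin{cases}\pm\bar z&S'=S,\\ 0&S'\neq S.\end{cases}
\]
The finite abelian group generated by the $z_S$ thus surjects onto $\langle\bar z\rangle^{\mathfrak S_r}$, and hence onto $(\Z/N)^{\mathfrak S_r}$. Every quotient of a finite abelian group is isomorphic to a subgroup of it.
\end{proof}

\subsection{Counting summands}
For fixed $h$ and $r$, we have
\[
|\mathfrak S_r|=\frac{(g-h)!}{6^r\,r!\,(g-h-3r)!}\sim\frac{g^{3r}}{6^r\,r!}\qquad(g\to\infty).
\]

\begin{proof}[Proof of Theorem \ref{thmA}]
For each prime $p$ dividing $N$, put $d_p=2p(p-1)(v_p(N)+4)+1$, and let $d$ be the largest $d_p$. Apply Theorem \ref{thmB} with $j=v_p(N)+4$. It gives an integer $h$ and, for each $g\geq h$, a torsion class in $H_{d_p}(\I_h^1;\Z)$ whose image in $H_{d_p}(\I_g;\Z)$ has order divisible by $p^{v_p(N)}$. The same holds for its image in $H_{d_p}(\I_g^1;\Z)$, since $\I_h^1\to\I_g$ factors through $\I_g^1$.

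By Proposition \ref{prop:abelian}, the group $H_{d+r}(G;\Z)$ contains a direct sum of $|\mathfrak S_{d+r-d_p}|$ copies of $\Z/p^{v_p(N)}$. For large $g$, this number is at least a positive constant times $g^{3r}$. Taking the direct sum over the primes dividing $N$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} J.~Birman and R.~Craggs, \emph{The $\mu$-invariant of 3-manifolds and certain structural properties of the group of homeomorphisms of a closed, oriented 2-manifold}, Trans. Amer. Math. Soc. 237 (1978).

\bibitem{BrendleFarb} T.~Brendle and B.~Farb, \emph{The Birman--Craggs--Johnson homomorphism and abelian cycles in the Torelli group}, Math. Ann. 338 (2007).

\bibitem{Calegari} F.~Calegari, \emph{The stable homology of congruence subgroups}, Geom. Topol. 19 (2015).

\bibitem{CE} F.~Calegari and M.~Emerton, \emph{Homological stability for completed homology}, Math. Ann. 364 (2016).

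\bibitem{FGV} T.~Feng, S.~Galatius and A.~Venkatesh, \emph{The Galois action on symplectic $K$-theory}, Invent. Math. 230 (2022).

\bibitem{Gaifullin} A.~Gaifullin, \emph{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.

\bibitem{GMT} S.~Galatius, I.~Madsen and U.~Tillmann, \emph{Divisibility of the stable Miller--Morita--Mumford classes}, J. Amer. Math. Soc. 19 (2006).

\bibitem{Holden} A.~Holden, \emph{The Birman--Craggs--Johnson homomorphism and the handlebody Torelli group}, arXiv:2607.25191.

\bibitem{Jacobowitz} R.~Jacobowitz, \emph{Hermitian forms over local fields}, Amer. J. Math. 84 (1962).

\bibitem{JohnsonTau} D.~Johnson, \emph{An abelian quotient of the mapping class group $\mathcal I_g$}, Math. Ann. 249 (1980).

\bibitem{JohnsonBCJ} D.~Johnson, \emph{Quadratic forms and the Birman--Craggs homomorphisms}, Trans. Amer. Math. Soc. 261 (1980).

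\bibitem{JohnsonIII} D.~Johnson, \emph{The structure of the Torelli group III}, Topology 24 (1985).

\bibitem{KM} N.~Kawazumi and S.~Morita, \emph{The primary approximation to the cohomology of the moduli space of curves and cocycles for the stable characteristic classes}, Math. Res. Lett. 3 (1996).

\bibitem{KRW} A.~Kupers and O.~Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi 8 (2020).

\bibitem{Mennicke} J.~Mennicke, \emph{Zur Theorie der Siegelschen Modulgruppe}, Math. Ann. 159 (1965).

\bibitem{MvdK} B.~Mirzaii and W.~van der Kallen, \emph{Homology stability for unitary groups}, Doc. Math. 7 (2002).

\bibitem{Mumford} D.~Mumford, \emph{Towards an enumerative geometry of the moduli space of curves}, in Arithmetic and Geometry II, Progr. Math. 36, Birkh\"auser, 1983.

\bibitem{Vladimirov} A.~Vladimirov, \emph{Torsion in the homology of the Torelli group and the Birman--Craggs--Johnson homomorphism}, arXiv:2607.02107.

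\end{thebibliography}

\end{document}
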